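\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\db}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Extension on weakly pseudoconvex manifolds]{Extension of cohomology classes on weakly pseudoconvex K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the extension theorem of Cao--Demailly--Matsumura and Zhou--Zhu holds on every weakly pseudoconvex K\"ahler manifold, in all degrees and for weights with arbitrary singularities. The cohomology groups need not be Hausdorff. This settles a question of Cao--Demailly--Matsumura. We also prove the optimal $L^2$ estimate in this generality, extending a theorem of Qing--Zhou--Zhu for holomorphically convex manifolds.
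\end{abstract}

\maketitle

\section{Introduction and main results}

Let $L$ be a holomorphic line bundle on a complex manifold $X$ of dimension $n$, and put $\K=\mathcal O_X(K_X\otimes L)$. If $\mathcal J'\subset\mathcal J$ are coherent ideal sheaves, then $\mathcal J/\mathcal J'$ lives on a possibly non-reduced subvariety. One asks whether its cohomology classes extend to $X$, that is, whether
\[H^q(X,\K\otimes\mathcal J)\longrightarrow H^q(X,\K\otimes\mathcal J/\mathcal J')\]
is onto.

For multiplier ideal sheaves, Cao--Demailly--Matsumura \cite{CDM} and Zhou--Zhu \cite{ZZ} answered this on holomorphically convex K\"ahler manifolds. They solve a $\db$-equation up to a small error, and then remove the error by using that cohomology is Hausdorff. This property can fail when $X$ is only \textbf{weakly pseudoconvex}, meaning that it has a smooth plurisubharmonic (psh) exhaustion function. Whether the theorem survives in that case was left open in \cite[footnote to Lemma 1.4]{CDM}.

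We show that it does. Two points are new. First, the strong openness theorem has a local form whose constant is polynomial in the scale (Lemma \ref{l:point}). It lets us improve an approximate solution on a slightly smaller sublevel set, and an iteration then gives an exact solution. Second, the same estimate sharpens H\"ormander's inequality (Lemma \ref{l:refined}), so that a cohomology class can be followed through a weak limit.

As in \cite{ZZ}, a \textbf{singular Hermitian metric} $h$ on $L$ is locally $e^{-\phi}$ with $\phi$ quasi-psh. Its \textbf{multiplier ideal sheaf} $\I(h)$ consists of the holomorphic germs $f$ with $|f|^2e^{-\phi}$ locally integrable.

\begin{thm}\label{t:main}
Let $(X,\omega)$ be a weakly pseudoconvex K\"ahler manifold, $h$ a singular Hermitian metric on $L$, and $\psi\in L^1_\loc(X)$ locally bounded above. Suppose that, for some continuous function $\alpha>0$, we have as currents
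\begin{enumerate}
\item[$(i)$] $\ii\Theta_{L,h}+\ddb\psi\ge0$,
\item[$(ii)$] $\ii\Theta_{L,h}+(1+\alpha)\ddb\psi\ge0$.
\end{enumerate}
Then for all $q\ge0$ the natural map
\[H^q\big(X,\K\otimes\I(he^{-\psi})\big)\longrightarrow H^q\big(X,\K\otimes\I(h)\big)\]
is injective. Equivalently, for all $q\geq0$ the natural map
\[H^q\big(X,\K\otimes\I(h)\big)\longrightarrow H^q\big(X,\K\otimes\I(h)/\I(he^{-\psi})\big)\]
is surjective.
\end{thm}

\begin{remark}
For holomorphically convex $X$ this is \cite[Theorem 1.1]{ZZ}, proved earlier in \cite{CDM} when $\psi$ has neat analytic singularities. On weakly pseudoconvex manifolds, Koziarz \cite{Koz} extended classes from smooth compact hypersurfaces, and Chen--Rao \cite{CR} extended closed forms from smooth hypersurfaces under a strict positivity condition. Both use smooth metrics. For $q=0$, sections satisfying an integrability condition were extended in \cite{D16} and \cite[Theorem 1.2]{ZZ}.\qed
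\end{remark}

\begin{remark}
A complete K\"ahler metric cannot replace the exhaustion. On $\mathbb C^2\setminus\{0\}$ with $\psi=\log|z_1|^2$, the function $1/z_2$ on $\{z_1=0\}$ does not extend, by Hartogs' theorem. Nor can $\alpha$ be zero. If $X$ is compact and connected and $D\neq0$ is an effective divisor, then $H^n(X,K_X)\to H^n(X,K_X+D)=0$ is not injective. Our proof uses the smoothness of the exhaustion, and we do not know whether continuity is enough.\qed
\end{remark}

We turn to estimates. An $L$-valued $(n,q)$-form $v$ is called a \textbf{representative} if $|v|^2_{\omega,h}$ and $|\db v|^2_{\omega,h}e^{-\psi}$ are locally integrable. It defines a class in $H^q(X,\K\otimes\I(h)/\I(he^{-\psi}))$, and all classes arise in this way. A closed representative is an extension of its class to $X$. Following \cite{QZZ}, put
\[M_\psi(v)=\sup_{Z\Subset X}\ \limsup_{t\to-\infty}\int_{Z\cap\{t<\psi<t+1\}}|v|^2_{\omega,h}e^{-\psi}dV_\omega .\]

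\begin{definition}
Let $\alpha_0\in(-\infty,+\infty]$ and $\alpha\in(0,+\infty]$. A smooth function $\eta>0$ on $(-\infty,\alpha_0)$ is \textbf{$\alpha$-admissible} if
\[\eta'<0<\eta'',\qquad \eta\eta''<(\eta')^2,\qquad -\eta/\eta'\ge1/\alpha,\]
if $\eta''$ is nondecreasing near $-\infty$, and if $C_\eta:=-\lim_{t\to-\infty}\eta'(t)$ is finite.
\end{definition}

This is a way of writing the gain functions of Guan--Zhou \cite{GZa}. A function $R$ in the class $\mathfrak R_{\alpha_0,\alpha}$ of \cite{ZZ,QZZ} gives an admissible $\eta$ with $\eta''=1/R$ and $C_\eta=\frac1{\alpha R(\alpha_0)}+\int_{-\infty}^{\alpha_0}\frac{dt}{R(t)}$.

\begin{thm}\label{t:opt}
Let $\eta$ be $\alpha$-admissible on $(-\infty,\alpha_0)$. Let $X$, $h$ and $\psi$ be as in Theorem \ref{t:main}, with $\sup_\Omega\psi<\alpha_0$ for all $\Omega\Subset X$. Assume $(i)$, and $(ii)$ for the constant $\alpha$; if $\alpha=+\infty$, read $(ii)$ as $\ddb\psi\ge0$. Then for every representative $v$, of any degree, with $M_\psi(v)<+\infty$, there is a $\db$-closed representative $F$ of the same class such that
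\begin{equation}\label{e:opt}
\int_X|F|^2_{\omega,h}\,e^{-\psi}\eta''(\psi)\,dV_\omega\le C_\eta M_\psi(v).
\end{equation}
\end{thm}

\begin{remark}\label{r:QZZ}
The constant is optimal already for $q=0$; see \cite{GZa}. In that degree the estimate is due to Zhou--Zhu \cite[Theorem 1.2]{ZZ}. Qing--Zhou--Zhu \cite[Theorem 1.2]{QZZ} proved it in all degrees for holomorphically convex $X$, with $M_\psi(v)$ replaced by its infimum over the smooth representatives of the class. When cohomology is Hausdorff, their form follows from ours by a weak limit. On weakly pseudoconvex manifolds their form is false (Example \ref{ex}). Remark 1.4 of \cite{QZZ} also announces an optimal extension theorem for smooth closed forms on weakly pseudoconvex manifolds, which we have not seen.\qed
\end{remark}

\section{Applications of Theorem \ref{t:main}}

The injectivity theorems of Koll\'ar \cite{Kol}, Enoki \cite{En}, Takegoshi \cite{Ta} and Matsumura \cite{Ma} were unified for holomorphically convex manifolds in \cite[Theorem 2.1]{ZZ}. The deduction given there now yields the following.

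\begin{thm}\label{t:inj}
Let $X$ be a weakly pseudoconvex K\"ahler manifold. Let $(L_1,h_1)$ and $(L_2,h_2)$ be line bundles with singular Hermitian metrics such that $\ii\Theta_{h_1}\ge0$ and $\ii\Theta_{h_1}\ge b\ii\Theta_{h_2}$ for some $b>0$. Let $s\in H^0(X,L_2)$ vanish identically on no component of $X$, and let $|s|_{h_2}$ be locally bounded. Then multiplication by $s$,
\[H^q\big(X,K_X\otimes L_1\otimes\I(h_1)\big)\longrightarrow H^q\big(X,K_X\otimes L_1\otimes L_2\otimes\I(h_1h_2)\big),\]
is injective for all $q$.
\end{thm}

\begin{proof}
Take $L=L_1\otimes L_2$, $h=h_1h_2$, $\psi=\log|s|^2_{h_2}$ and $\alpha=b$. The Poincar\'e--Lelong formula gives $(i)$ and $(ii)$. Multiplication by $s$ is an isomorphism from $L_1\otimes\I(h_1)$ onto $L\otimes\I(he^{-\psi})$, so Theorem \ref{t:main} applies.
\end{proof}

\begin{remark}
For smooth metrics, Ohsawa \cite{Oh} showed that the kernel lies in the closure of zero. Theorem \ref{t:inj} shows that it is zero.\qed
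\end{remark}

In particular, Koll\'ar's torsion-freeness theorem holds without properness.

\begin{cor}
Let $X$ be a connected weakly pseudoconvex K\"ahler manifold, and let $\ii\Theta_{L,h}\ge0$. Let $\pi$ be a holomorphic map from $X$ to a complex manifold which is a submersion at some point. Then all the sheaves $R^q\pi_*(\K\otimes\I(h))$ are torsion-free.
\end{cor}

\begin{proof}
The preimage of a coordinate ball $V$ is weakly pseudoconvex. A nonzero $s\in\mathcal O(V)$ pulls back to a function that vanishes identically on no component of $\pi^{-1}(V)$. Apply Theorem \ref{t:inj} with $L_2$ trivial, and pass to stalks.
\end{proof}

The next example is of the classical small-divisor type. It shows that non-Hausdorff groups do occur, and it justifies Remark \ref{r:QZZ}.

\begin{example}\label{ex}
Choose an irrational $\vartheta$, an infinite set $\mathcal N$ of positive integers, and numbers $\eps_k\equiv k\vartheta \pmod 1$ with $|\eps_k|\le k^{-2k}$ for $k\in\mathcal N$. Let $\Delta$ be the unit disc, and let $Y$ be the quotient of $\mathbb C\times\Delta$ by
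\[(z,w)\sim(z+1,w)\sim(z+\ii,e^{2\pi\ii\vartheta}w).\]
The flat metric is K\"ahler, and $-\log(1-|w|^2)$ is a psh exhaustion. The forms $b_k=e^{-2\pi\ii\eps_k\operatorname{Im}z}w^{k-1}dw\wedge dz$ descend to $Y$ and satisfy $\db b_k=\pi\eps_k\,d\bar z\wedge b_k$. Hence
\[g_m=\sum_{k\in\mathcal N,\,k\ge m}k^k\,\db b_k\]
are smooth closed forms in a single class, and $\|g_m\|_{L^2(Y)}\to0$.

This class is nonzero. A primitive of $g_1$ would be holomorphic in $w$. For $k\in\mathcal N$ its term in $w^{k-1}$ would be $k^kb_k$, because a nontrivial unitary flat line bundle on an elliptic curve has no nonzero section. Such a power series diverges.

Now take $X=Y\times\Delta$, $L$ trivial and $\psi=\log|s|^2$, where $s$ is the last coordinate. The forms $ds\wedge g_m$ represent one nonzero class, and $M_\psi(ds\wedge g_m)\to0$. With the infimum on its right side, \eqref{e:opt} would force $F=0$.\qed
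\end{example}

\section{Some results used in the proofs}

Fix a smooth psh exhaustion $\Psi$ and put $X_c=\{\Psi<c\}$. Write $h=h_0e^{-\phi}$ with $h_0$ smooth, and put $\varphi=\phi+\psi$. For a weight $\mu$ let
\[\|w\|_{\mu,U}^2=\int_U|w|^2_{\omega,h_0}e^{-\mu}dV_\omega,\]
and let $L^2(U,\mu)$ be the corresponding Hilbert space. On a relatively compact set we may replace $\alpha$ by a smaller positive constant, by taking a convex combination of $(i)$ and $(ii)$. Then $\varphi$ and $\varphi+\alpha\psi$ agree almost everywhere with quasi-psh functions.

Let $\mathcal L^q_\mu$ be the sheaf of $L$-valued $(n,q)$-forms $w$ with $w,\db w\in L^2_\loc(\mu)$. By Lemma \ref{l:Hor} below, $\mathcal L_\phi^\bullet$, $\mathcal L_\varphi^\bullet$ and their quotient are fine resolutions of $\K\otimes\I(h)$, $\K\otimes\I(he^{-\psi})$ and their quotient. Thus two representatives have the same class exactly when they differ by $w+\db b$, with $w\in\Gamma(X,\mathcal L^q_\varphi)$ and $b\in\Gamma(X,\mathcal L^{q-1}_\phi)$.

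We use the following fact without comment. If $y_\nu\rightharpoonup y$ weakly in $L^2_\loc$ and $0\le p_\nu\to p$ almost everywhere, then $\int|y|^2p\le\liminf\int|y_\nu|^2p_\nu$.

\begin{lem}[{\cite[Proposition 3.12]{D16}}]\label{l:Dem}
Let $(U,\omega)$ be a K\"ahler manifold that admits a complete K\"ahler metric. Let $\Theta$ be the curvature of a smooth metric on $L$, let $\tau,A>0$ be smooth and bounded, and put
\[\mathrm B=[\,\tau\ii\Theta-\ddb\tau-A^{-1}\ii\partial\tau\wedge\db\tau,\ \Lambda_\omega].\]
Suppose $\delta>0$ and $\mathrm B+\delta>0$ on $(n,q+1)$-forms. If $g$ is a closed $L^2$ form of this bidegree and the right side below is finite, then $g=\db y+\sqrt\delta\,z$ with
\[\int_U\frac{|y|^2}{\tau+A}\,dV_\omega+\int_U|z|^2dV_\omega\le\int_U\langle(\mathrm B+\delta)^{-1}g,g\rangle\,dV_\omega.\]
\end{lem}

We also need three facts from \cite[Theorem 1.5, Lemma 6.9 and \S3]{D82}. If $\Sigma$ is a nowhere dense analytic set near $\overline{X_c}$, then $X_c\setminus\Sigma$ admits a complete K\"ahler metric. An equation $\db y=g$ between $L^2_\loc$ forms extends across $\Sigma$. For an $(n,q)$-form $w$, the density $|w|_\omega^2dV_\omega$ decreases when $\omega$ increases.

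\begin{lem}[{\cite[Lemma 3.9 and Subsection 4.2]{ZZ}}]\label{l:reg}
Let $\Omega\Subset\Omega_1\Subset X$, and let $(i)$ and $(ii)$ hold on $\Omega_1$ with a finite constant $\alpha$. There are nowhere dense analytic sets $\Sigma_\nu$ near $\overline\Omega$, functions $\phi_\nu,\psi_\nu$ smooth on $\Omega\setminus\Sigma_\nu$, and positive numbers $\eps_\nu\to0$ with the following properties, where $\varphi_\nu=\phi_\nu+\psi_\nu$.
\begin{enumerate}
\item[$(a)$] Almost everywhere on $\Omega$, we have $\varphi_\nu\to\varphi$, $\psi_\nu\to\psi$, $\phi_\nu\ge\phi$, $\varphi\le\varphi_\nu\le\mathrm{const}$ and $\psi_\nu\le\sup_{\Omega_1}\psi$.
\item[$(b)$] On $\Omega\setminus\Sigma_\nu$, both $\gamma_\nu:=\ii\Theta_{L,h_0}+\ddb\varphi_\nu$ and $\gamma_\nu+\alpha\ddb\psi_\nu$ are at least $-\eps_\nu\omega$.
\end{enumerate}
\end{lem}

\begin{lem}[{\cite[Theorem 4.4.2]{H90}, \cite[\S2.1]{H65}}]\label{l:Hor}
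Let $U\subset\mathbb C^n$ be bounded and pseudoconvex, let $\mu$ be psh on $U$, and let $q\ge1$. Every closed $(0,q)$-form $g\in L^2(U,\mu)$ is $\db b$ with $\|b\|_\mu\le C_n\operatorname{diam}(U)\|g\|_\mu$. If $U$ is a ball and $\mu$ is smooth on $\overline U$, then every $(0,q)$-form $x=\sum x_Jd\bar z_J$ in $\operatorname{Dom}\db\cap\operatorname{Dom}\db^*_\mu$ satisfies
\begin{equation}\label{e:MKH}
\sum_J\|\db x_J\|_\mu^2\le C_n\big(\|\db x\|_\mu^2+\|\db^*_\mu x\|_\mu^2\big).
\end{equation}
\end{lem}

In the first situation, let $P$ be the orthogonal projection onto $\ker\db$. For $g$ of positive degree, let $Gg$ be the minimal solution of $\db b=Pg$, and put $\Pi g=0$. In degree zero put $G=0$ and $\Pi=P$. These operators are bounded, and on $\operatorname{Dom}\db$ we have $G\db=1-P$ and
\begin{equation}\label{e:hom}
\db G+G\db=1-\Pi.
\end{equation}

The next lemma is the twisted estimate of \cite{GZa,D16,ZZ}, arranged for forms that need not be smooth. A \emph{truncation at level $t$} is a smooth convex function $\sigma$ that is constant near $-\infty$, has $\operatorname{supp}\sigma''\subset(t,t+1)$, and satisfies $\sigma(s)=s$ for $s\ge t+1$. Then $\sigma(s)\ge\max(s,t)$. We put $\theta=1-\sigma'$.

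\begin{lem}\label{l:cut}
Let $\Omega=X_c\Subset\Omega_1\Subset X$, and let $(i)$ and $(ii)$ hold on $\Omega_1$ with a constant $\alpha\le+\infty$. Let $\eta$ be $\alpha$-admissible on $(-\infty,\alpha_0)$, where $\sup_{\Omega_1}\psi<\alpha_0$, and let $\sigma$ be a truncation at level $t<\alpha_0-1$. Let $F\in L^2(\Omega,\phi)$ be an $(n,q)$-form with $\db F\in L^2(\Omega,\varphi)$. For each $\delta>0$ there is $y\in L^2(\Omega,\varphi)$ such that $F'=\theta(\psi)F-y$ satisfies
\begin{multline}\label{e:cut}
\int_\Omega\Big(\eta''(\sigma(\psi))|y|^2+\frac{|\eta'(\sigma(\psi))|}{\delta}|\db F'|^2\Big)e^{-\varphi}dV_\omega\\
\le C_\eta\Big(\big\|\sqrt{\sigma''(\psi)}\,F\big\|_{\varphi,\Omega}+\sqrt{2/\delta}\,\big\|\theta(\psi)\db F\big\|_{\varphi,\Omega}\Big)^2.
\end{multline}
If $\db F=0$, we can also arrange that $\db F'=0$.
\end{lem}

\begin{proof}
For $q=n$ take $y=0$. Otherwise put $\chi=-\eta/\eta'$ and $\zeta=-\log(-\eta'/C_\eta)$. Then $\zeta\ge0$, $\zeta'>0$, $\chi'<0$, and
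\[\chi\zeta'-\chi'=1,\qquad\chi\zeta''-\chi''=-\chi'\zeta',\qquad\zeta'e^{-\zeta}=\eta''/C_\eta.\]
Let $J=[t,\max(t+1,\sup_{\Omega_1}\psi)]$. If $\alpha=+\infty$, replace it by a finite number with $\chi\ge1/\alpha$ on $J$. Apply Lemma \ref{l:reg}. The function $\sigma_\nu=\sigma(\psi_\nu)$ takes its values in $J$.

On $\Omega\setminus\Sigma_\nu$ use the metric $h_0e^{-\varphi_\nu-\zeta(\sigma_\nu)}$, with $\tau=\chi(\sigma_\nu)$ and $A=-(\chi'/\zeta')(\sigma_\nu)$. Then $\tau+A=1/\zeta'(\sigma_\nu)$. The $(1,1)$-form defining $\mathrm B$ equals
\[\tau\gamma_\nu+\ddb\sigma_\nu\ \ge\ \sigma''(\psi_\nu)\ii\partial\psi_\nu\wedge\db\psi_\nu-\chi(t)\eps_\nu\omega.\]
Here we used $(b)$ and $0\le\sigma'(\psi_\nu)/\tau\le\alpha$. For large $\nu$, therefore, $\mathrm B+\delta\ge\sigma''(\psi_\nu)\mathrm E\mathrm E^*+\delta/2$, where $\mathrm E$ is exterior multiplication by $\db\psi_\nu$. So the closed form
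\[g=\db\big(\theta(\psi_\nu)F\big)=-\sigma''(\psi_\nu)\db\psi_\nu\wedge F+\theta(\psi_\nu)\db F\]
satisfies
\begin{equation}\label{e:rhs}
\Big(\int\langle(\mathrm B+\delta)^{-1}g,g\rangle dV_\omega\Big)^{1/2}\le\big\|\sqrt{\sigma''(\psi_\nu)}F\big\|_{\varphi_\nu}+\sqrt{2/\delta}\,\big\|\theta(\psi_\nu)\db F\big\|_{\varphi_\nu}.
\end{equation}
By $(a)$, the two integrands on the right are at most $\sigma''(\psi_\nu)e^{-\psi_\nu}|F|^2e^{-\phi}$ and $\theta(\psi_\nu)^2|\db F|^2e^{-\varphi}$. The function $\sigma''(s)e^{-s}$ is bounded. By dominated convergence, the upper limit of the right side of \eqref{e:rhs} is at most the bracket in \eqref{e:cut}.

Lemma \ref{l:Dem} requires $g\in L^2$. To ensure this, note that
\[\omega'=\gamma_\nu+\alpha\ddb\sigma_\nu+(1+\eps_\nu)\omega\ \ge\ \omega+\alpha\sigma''(\psi_\nu)\ii\partial\psi_\nu\wedge\db\psi_\nu\]
is K\"ahler. For $\kappa>0$, the form $g$ is $L^2$ with respect to $\omega+\kappa\omega'$. The bound \eqref{e:rhs} holds for that metric with the same right side. Apply Lemma \ref{l:Dem} to it and take a weak limit as $\kappa\to0$. We obtain $y_\nu,z_\nu$ satisfying the estimate of Lemma \ref{l:Dem} for $\omega$, with the square of the right side of \eqref{e:rhs} as the bound, and
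\[\db\big(\theta(\psi_\nu)F-y_\nu\big)=\sqrt\delta\,z_\nu .\]
The forms $y_\nu,z_\nu$ are bounded in $L^2(\Omega)$, so this equation extends across $\Sigma_\nu$. A weak limit as $\nu\to\infty$ gives \eqref{e:cut}. If $\db F=0$, take a further weak limit as $\delta\to0$.
\end{proof}

The remaining lemmas are local. In them, $B\subset\mathbb C^n$ is a ball and we assume:
\begin{equation}\tag{$*$}
\text{near $\overline B$, $\varphi$ and $\varphi+\alpha\psi$ are psh, and $\psi$ and $\varphi-\psi$ are bounded above.}
\end{equation}
Here $\alpha>0$ is a finite constant. This is our situation in a chart where $L$ is trivial, once the weight of $h_0$ is absorbed into $\varphi$.

\begin{lem}\label{l:point}
Assume $(*)$. There are $a,N,r_0>0$ and $W\in L^1(B)$ such that
\[|f(x)|^2e^{-\varphi(x)-2a\psi(x)}\le r^{-N}W(x)\int_{B(x,r)}|f|^2d\lambda\]
for almost every $x\in B$, all $0<r\le r_0$, and all sections $f$ of $\I(e^{-\varphi})$ on $B(x,r)$. The number $a$ can be taken arbitrarily small.
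\end{lem}

\begin{proof}
Let $g=(g_1,\dots,g_p)$ generate the coherent ideal $\I(e^{-\varphi})$ near $\overline B$. By the strong openness theorem \cite{GZb}, $|g|^2e^{-(1+\eps)\varphi}\in L^1(B)$ for some $\eps>0$. By Skoda's theorem \cite{Sk}, $e^{-\eps'(\varphi+\alpha\psi)}\in L^1(B)$ for all small $\eps'>0$. Since
\[\varphi+2a\psi=\Big(1-\frac{2a}\alpha\Big)\varphi+\frac{2a}\alpha(\varphi+\alpha\psi),\]
H\"older's inequality gives $|g|^2e^{-\varphi-2a\psi}\in L^1(B)$ for all small $a>0$. By the mean value inequality, it now suffices to find $C$ and $N'$, independent of $x$, $r$ and $f$, with
\begin{equation}\label{e:div}
|f(x)|\le Cr^{-N'}|g(x)|\sup_{B(x,r/2)}|f|.
\end{equation}

By Hironaka's principalization theorem \cite{Hi,BM}, there is a proper holomorphic surjection $\pi$ from a manifold onto a neighborhood of $\overline B$ such that, in local coordinates $y$, we have $g\circ\pi=y^mg'$. Here $y^m$ is a monomial and the vector $g'$ vanishes nowhere. Cover $\pi^{-1}(\overline B)$ by finitely many relatively compact pieces of such charts.

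Let $x=\pi(y^0)$. For a small constant $\kappa$ independent of $x$ and $r$, the polydisc of radius $\rho=\kappa r$ about $y^0$ lies in a chart and maps into $B(x,r/2)$. On it, $f\circ\pi=y^mf_1$ with $f_1$ holomorphic. In the $j$-th coordinate, take the circle about $y^0_j$ of radius $\rho/4$ if $|y_j^0|\ge\rho/2$, and of radius $3\rho/4$ otherwise. Then $|y_j|\ge\rho/4$ on this circle. The maximum principle on the product of the circles gives
\[|f_1(y^0)|\le(4/\rho)^{|m|}\sup_{B(x,r/2)}|f|.\]
Since $|(y^0)^m|\le C|g(x)|$, this proves \eqref{e:div}.
\end{proof}

The last two lemmas are needed only for Theorem \ref{t:opt}. Let $B''\Subset B'\Subset B$ be concentric balls.

\begin{lem}\label{l:sob}
Assume $(*)$. Every function $\beta$ with $\beta,\db\beta\in L^2(B,\varphi)$ satisfies
\[\int_{B'}|\beta|^2(1+\psi^2)e^{-\varphi}d\lambda\le C\big(\|\beta\|_{\varphi,B}^2+\|\db\beta\|^2_{\varphi,B}\big).\]
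\end{lem}

\begin{proof}
Normalize the bracket on the right to be $1$. Fix a small $r_1>0$. For $r\le r_1$, cover $B'$ by balls $B(x_i,r)$ whose doubles $D_i$ lie in $B$ and have bounded overlap. By Lemma \ref{l:Hor}, $\beta=f_i+\beta_i$ on $D_i$, with $f_i$ holomorphic and $\|\beta_i\|_{\varphi,D_i}\le Cr\|\db\beta\|_{\varphi,D_i}$. By Lemma \ref{l:point},
\[\|f_i\|^2_{\varphi+2a\psi,B(x_i,r)}\le Cr^{-N}\|f_i\|^2_{\varphi,D_i}.\]
Summing over $i$ gives, for $k\ge0$,
\[\|\beta\|^2_{\varphi,B'\cap\{\psi<-k\}}\le C\big(r^2+r^{-N}e^{-2ak}\big).\]
With $r=r_1e^{-2ak/(N+2)}$, the right side decays exponentially in $k$. Multiply by $(k+2)^2$ and sum over $k$.
\end{proof}

\begin{lem}\label{l:refined}
Assume $(*)$, and put $\|g\|_*^2=\int_B|g|^2(1+\psi^2)^{-1}e^{-\varphi}d\lambda$. Every closed $(0,q)$-form $g\in L^2(B,\varphi)$ can be written on $B''$ as $g=w+\db b$, with
\[\|w\|_{\varphi,B''}+\|b\|_{\varphi,B''}\le C\|g\|_*.\]
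\end{lem}

\begin{proof}
If $q=0$, take $w=g$. Lemma \ref{l:point} gives the bound, because $(1+\psi^2)^{-1}e^{-\varphi}$ is bounded below by a positive constant.

Let $q\ge1$. Choose smooth psh functions $\varphi_\nu\downarrow\varphi$ near $\overline B$, and let $G_\nu$ and $P_\nu$ be the operators in \eqref{e:hom} for $L^2(B,\varphi_\nu)$. We first note that if $x_\nu\rightharpoonup x$ in $L^2(B)$ and $\|x_\nu\|_{\varphi_\nu}$ is bounded, then
\begin{equation}\label{e:ws}
\langle e,x_\nu\rangle_{\varphi_\nu}\to\langle e,x\rangle_\varphi\quad\text{for all }e\in L^2(B,\varphi).
\end{equation}
Indeed, $x_\nu e^{-\varphi_\nu/2}$ tends weakly to $xe^{-\varphi/2}$, and $e\,e^{-\varphi_\nu/2}$ tends strongly to $e\,e^{-\varphi/2}$.

Let $g'\in L^2(B,\varphi)$ have positive degree and support in $B'$. The forms $G_\nu g'$ are bounded in $L^2(B,\varphi_\nu)$, so along a subsequence they have a weak limit $b\in L^2(B,\varphi)$. We claim that
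\begin{equation}\label{e:claim}
\|b\|_\varphi\le C\|g'\|_*.
\end{equation}
Put $x_\nu=G_\nu^*b$, so that $\|x_\nu\|_{\varphi_\nu}\le C\|b\|_\varphi$. The identities $G_\nu P_\nu=G_\nu$ and $G_\nu\db=1-P_\nu$ show that $x_\nu$ is closed and that $\db^*_{\varphi_\nu}x_\nu=b-P_\nu b$. By \eqref{e:MKH}, the coefficients of a weak limit $x$ satisfy $\|x_J\|_\varphi+\|\db x_J\|_\varphi\le C\|b\|_\varphi$. Now \eqref{e:ws} and Lemma \ref{l:sob} give
\[\|b\|_\varphi^2=\lim\langle G_\nu g',b\rangle_{\varphi_\nu}=\lim\langle g',x_\nu\rangle_{\varphi_\nu}=\langle g',x\rangle_\varphi\le C\|g'\|_*\|b\|_\varphi.\]
This proves \eqref{e:claim}.

Finally take $\xi\in C_c^\infty(B')$ equal to $1$ on $B''$. By \eqref{e:hom},
\[\xi g=\db G_\nu(\xi g)+G_\nu(\db\xi\wedge g).\]
Pass to weak limits, and apply \eqref{e:claim} to $\xi g$ and to $\db\xi\wedge g$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

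Injectivity on $H^0$ is clear. Let $v\in\Gamma(X,\mathcal L_\phi^q)$ be such that $u=\db v$ lies in $L^2_\loc(\varphi)$. We must solve $\db w=u$ with $w\in L^2_\loc(\varphi)$. The first three subsections do this on a sublevel set $X_{c_0}$, and the last passes to $X$.

Fix $c_0$. We may assume that $\alpha$ is constant and $\psi\le-1$ on $X_{c_0+2}$. Below, $c_0\le c<c'\le c_0+1$. \emph{All constants are independent of $c$, $c'$, and of the parameters $k$ and $\delta$ introduced later.} Let $\mathcal D^j(U)$ be the space of $L$-valued $(n,j)$-forms $w$ with $w,\db w\in L^2(U,\varphi)$.

\subsection{Construction of a homotopy}

We construct linear operators $S$ and $T$ on $\mathcal D^\bullet(X_{c'})$, of degrees $0$ and $-1$, such that
\begin{gather}
\db S=S\db,\qquad 1-S=\db T+T\db,\qquad\|Tw\|_{\varphi,X_{c'}}\le C\|w\|_{\varphi,X_{c'}},\label{e:ST}\\
\|Sw\|^2_{\varphi+2a\psi,X_c}\le C(c'-c)^{-N}\|w\|^2_{\varphi,X_{c'}}.\label{e:gain}
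\end{gather}
Here $a\in(0,1]$ and $N$ are constants. The algebra is the usual \v Cech--Dolbeault comparison (compare \cite[\S9]{BT}).

Cover $\overline{X_{c_0+1}}$ by finitely many coordinate balls $B_i\Subset X_{c_0+2}$ on which $(*)$ holds. Choose $\xi_i\in C^\infty_c(B_i)$ with $\sum\xi_i=1$ on $X_{c_0+1}$. For an ordered tuple $I=(i_0,\dots,i_p)$, the set
\[U_I=B_{i_0}\cap\dots\cap B_{i_p}\cap X_{c'}\]
is pseudoconvex in the chart of $B_{i_0}$. So it carries operators $G$ and $\Pi$ satisfying \eqref{e:hom}, with norms bounded independently of $c'$.

Let $\mathcal C^{p,j}=\prod_I\mathcal D^j(U_I)$, with \v Cech differential $\check\delta$. On $\mathcal C^{p,j}$ put $D=\check\delta+(-1)^p\db$ and $H=(-1)^pG$. By \eqref{e:hom},
\[Q:=1-DH-HD=\Pi-\check\delta H-H\check\delta.\]
Thus $Q$ commutes with $D$ and is bounded for the weighted $L^2$ norms. It maps $\mathcal C^{p,j}$ into $\mathcal C^{p+1,j-1}$ if $j\ge1$, and it equals $\Pi$ on $\mathcal C^{p,0}$. Hence $Q^{n+1}$ takes values in holomorphic cochains.

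Let $\iota:\mathcal D^j(X_{c'})\to\mathcal C^{0,j}$ be restriction. For $f\in\mathcal C^{p,j}$ define
\[Ef=\sum_I\xi_{i_0}\db\xi_{i_1}\wedge\dots\wedge\db\xi_{i_p}\wedge f_I.\]
Then $D\iota=\iota\db$ and $E\iota=1$. Since $\sum\db\xi_i=0$, we also have $ED=\db E$. The operators
\[S=EQ^{n+1}\iota,\qquad T=EH(1+Q+\dots+Q^n)\iota\]
therefore satisfy \eqref{e:ST}.

We have $Sw=Ef$, where the $f_I$ are holomorphic and $\|f_I\|_{\varphi,U_I}\le C\|w\|_{\varphi,X_{c'}}$. Suppose $x\in X_c$ lies in the supports of $\xi_{i_0},\dots,\xi_{i_p}$. Since $\Psi$ is locally Lipschitz, the coordinate ball about $x$ of radius $\kappa(c'-c)$ lies in $U_I$, for a small constant $\kappa>0$. Apply Lemma \ref{l:point} to $f_I$ on this ball and integrate over $x$. This gives \eqref{e:gain}.

\subsection{Comparison of approximate solutions on two sublevel sets}

For $\delta>0$ define
\[m_\delta(c)=\inf_{w\in\mathcal D^q(X_c)}\Big(\|w\|^2_{\varphi,X_c}+\delta^{-1}\|u-\db w\|^2_{\varphi,X_c}\Big),\]
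and put $m_0=\|v\|^2_{\phi,X_{c_0+1}}+\|u\|^2_{\varphi,X_{c_0+1}}$. Taking $w=0$ shows that $m_\delta(c)\le m_0/\delta$. We claim that there is $C_1\ge1$ such that, for all $k\ge1$,
\begin{equation}\label{e:key}
m_\delta(c)\le C_1e^{2k}m_0+C_1e^{-ak}(c'-c)^{-N}m_\delta(c').
\end{equation}

Let $w\in\mathcal D^q(X_{c'})$ and put $u_1=u-\db w$. Define $F=v-Tu-Sw$. Since $u$ is closed, \eqref{e:ST} gives
\[\db F=u-\db Tu-S\db w=Su-S\db w=Su_1.\]
By \eqref{e:gain},
\begin{equation}\label{e:small}
\|Sw\|^2_{\varphi,X_c\cap\{\psi<-k\}}\le Ce^{-2ak}(c'-c)^{-N}\|w\|^2_{\varphi,X_{c'}},
\end{equation}
and the same holds with $u_1$ in place of $w$. We also have
\begin{equation}\label{e:fixed}
\|v\|^2_{\varphi,X_c\cap\{\psi>-k-1\}}+\|Tu\|^2_{\varphi,X_c}\le Ce^km_0.
\end{equation}

On $(-\infty,0)$ consider
\[\eta(t)=\frac{e^{at}-1}{a^2}-\Big(\frac1a+\frac1\alpha\Big)t+\frac1{\alpha^2}.\]
It satisfies $\eta''=e^{at}$ and $\eta'\le-1/\alpha$. The function $(\eta')^2-\eta\eta''$ has derivative $\eta'\eta''-\eta\eta'''<0$ and vanishes at $0$, so it is positive for $t<0$. Hence $-\eta/\eta'$ decreases to $1/\alpha$, and $\eta$ is $\alpha$-admissible.

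Apply Lemma \ref{l:cut} to $F$ on $X_c$, with this $\eta$ and a truncation at level $-k-1$ satisfying $\sigma''\le2$. We obtain $F'=\theta(\psi)F-y$ with
\begin{multline*}
e^{-ak}\|y\|^2_{\varphi,X_c}+\delta^{-1}\|\db F'\|^2_{\varphi,X_c}\\
\le C\Big(\|F\|^2_{\varphi,X_c\cap\{-k-1<\psi<-k\}}+\delta^{-1}\|Su_1\|^2_{\varphi,X_c\cap\{\psi<-k\}}\Big).
\end{multline*}
The new approximate solution is
\[w'=v-F'=(1-\theta(\psi))v+\theta(\psi)(Tu+Sw)+y.\]
Here $1-\theta(\psi)$ vanishes where $\psi\le-k-1$, and $\theta(\psi)$ vanishes where $\psi\ge-k$. So $w'\in\mathcal D^q(X_c)$, and $u-\db w'=\db F'$. By \eqref{e:small} and \eqref{e:fixed},
\begin{multline*}
\|w'\|^2_{\varphi,X_c}+\delta^{-1}\|u-\db w'\|^2_{\varphi,X_c}\\
\le Ce^{ak}\Big(e^km_0+e^{-2ak}(c'-c)^{-N}\big(\|w\|^2_{\varphi,X_{c'}}+\delta^{-1}\|u_1\|^2_{\varphi,X_{c'}}\big)\Big).
\end{multline*}
Taking the infimum over $w$ proves \eqref{e:key}.

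\subsection{Iteration and an exact solution on a sublevel set}

We absorb the last term of \eqref{e:key} by an iteration of the kind used in elliptic regularity theory. Put $c_j=c_0+1-2^{-j}$ for $j\ge0$. Choose $\ell\ge1$ with $C_12^Ne^{-a\ell}\le e^{-1}$. Applying \eqref{e:key} with $(c,c',k)=(c_j,c_{j+1},\ell(j+1))$ gives
\[m_\delta(c_j)\le C_1e^{2\ell(j+1)}m_0+e^{-(j+1)}m_\delta(c_{j+1}).\]
Hence, for every $p\ge1$,
\[m_\delta(c_0)\le C_1m_0\sum_{j=0}^{p-1}e^{2\ell(j+1)-j(j+1)/2}+e^{-p(p+1)/2}\,\frac{m_0}\delta.\]
Let $p\to\infty$ with $\delta$ fixed. The series converges, so $m_\delta(c_0)\le C_2m_0$ with $C_2$ independent of $\delta$.

As $\delta\to0$, almost minimizing forms $w_\delta$ stay bounded in $L^2(X_{c_0},\varphi)$, and $\db w_\delta\to u$. A weak limit $w$ satisfies
\[\db w=u\ \text{ on }X_{c_0},\qquad\|w\|^2_{\varphi,X_{c_0}}\le C_2m_0.\]

\subsection{Passage to $X$ and the end of the proof}

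For each integer $j\ge1$ we now have $w_j\in L^2(X_j,\varphi)$ with $\db w_j=u$. Let $\{\rho_j\}$ be a locally finite smooth partition of unity on $\mathbb R$ with $\operatorname{supp}\rho_j\subset(-\infty,j)$. Put
\[\tilde w=\sum_j\rho_j(\Psi)w_j,\qquad b=\sum_j\rho_j'(\Psi)w_j.\]
Both forms lie in $L^2_\loc(\varphi)$, and $g:=\db\tilde w-u=\db\Psi\wedge b$ is closed.

Choose a smooth function $\mu$ with $\mu'\ge0$ and $\mu''\ge1$ on $[\inf\Psi,\infty)$, growing so fast that $\|b\|_{\varphi+\mu(\Psi),X}<\infty$. Then $\ddb\mu(\Psi)\ge\ii\partial\Psi\wedge\db\Psi$. Use Lemma \ref{l:reg} on $X_j$. Apply Lemma \ref{l:Dem} on $X_j\setminus\Sigma_\nu$, with the weight $\varphi_\nu+\mu(\Psi)$, $\tau=A=1$ and $\delta=2(q+1)\eps_\nu$. This gives $g=\db y+\sqrt\delta\,z$ on $X_j$, with
\[\tfrac12\|y\|^2_{\varphi_\nu+\mu(\Psi),X_j}+\|z\|^2_{\varphi_\nu+\mu(\Psi),X_j}\le\|b\|^2_{\varphi+\mu(\Psi),X}.\]
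Take weak limits, first as $\nu\to\infty$ and then as $j\to\infty$. We get $y\in L^2_\loc(\varphi)$ with $\db y=g$ on $X$. Then $\db(\tilde w-y)=u$, which proves injectivity. Surjectivity follows from the long exact sequence.\qed

\section{Proof of Theorem \ref{t:opt}}

By Theorem \ref{t:main}, $\db v=\db w$ for some $w\in L^2_\loc(\varphi)$. Then $F^0=v-w$ is a closed representative of the class of $v$. On a compact set, the integral of $|w|^2e^{-\varphi}$ over $\{\psi<t+1\}$ tends to zero as $t\to-\infty$. Hence $M_\psi(F^0)=M_\psi(v)$, and we call this number $M$.

For an integer $j\ge1$, let $\mathcal A_j$ be the affine space of closed forms $F$ on $X_j$ with $F-F^0\in L^2(X_j,\varphi)$. For a function $p\ge0$ of one variable, put
\[N_{j,p}(F)=\int_{X_j}|F|^2p(\psi)e^{-\varphi}dV_\omega.\]
Suppose $p$ is continuous on $(-\infty,\alpha_0)$, and nondecreasing and integrable near $-\infty$. Then $N_{j,p}(F^0)<\infty$. Indeed, the integrals of $|F^0|^2e^{-\varphi}$ over $X_j\cap\{t<\psi<t+1\}$ are bounded as $t\to-\infty$, and we can sum over $t\in\frac12\mathbb Z$. Thus $N_{j,p}$ is finite on $\mathcal A_j$.

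\subsection{The optimal bound on sublevel sets}

We show that every $\alpha$-admissible $\eta$ satisfies
\begin{equation}\label{e:inf}
\inf_{\mathcal A_j}N_{j,\eta''}\le C_\eta M.
\end{equation}
Let $\kappa>0$. Apply Lemma \ref{l:cut} to $F^0$ on $X_j$, with a truncation at level $t$ satisfying $\sigma''\le1+\kappa$. The resulting closed form $F'=\theta(\psi)F^0-y$ lies in $\mathcal A_j$. For very negative $t$ we have $\eta''(\sigma(\psi))\ge\eta''(\psi)$, and so
\[N_{j,\eta''}(y)\le(1+\kappa)\,C_\eta\,\|F^0\|^2_{\varphi,X_j\cap\{t<\psi<t+1\}}.\]
Also $N_{j,\eta''}(\theta(\psi)F^0)\to0$ as $t\to-\infty$, by dominated convergence. Letting $t\to-\infty$ and then $\kappa\to0$ gives \eqref{e:inf}.

\subsection{An additional uniform bound}

Fix $t_1<\alpha_0$. Choose a smooth convex function $\eta_1$ that vanishes on $[t_1,\infty)$ and has $\eta_1''(t)=(1+t^2)^{-1}$ for $t\le t_1-1$. Put $C'=\int_{\mathbb R}\eta_1''$.

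There is $\eps_0>0$ such that $\eta+\eps\eta_1$ is $\alpha$-admissible for $0\le\eps\le\eps_0$. To see this, note that $\eta=O(|t|)$ and $\eta''=o(1/|t|)$ at $-\infty$, since $\eta''$ is monotone and integrable there. Thus $(\eta')^2-\eta\eta''$ tends to $C_\eta^2$ and has a positive lower bound on $(-\infty,t_1]$. The perturbation changes this expression uniformly by $O(\eps)$, so it stays positive. It follows that $-(\eta+\eps\eta_1)/(\eta+\eps\eta_1)'$ is decreasing. This quotient is unchanged for $t\ge t_1$, so it is at least $1/\alpha$. The other conditions are clear.

Write $J_0=N_{j,\eta''}$ and $J_1=N_{j,\eta_1''}$. By \eqref{e:inf},
\begin{equation}\label{e:pert}
\inf_{\mathcal A_j}(J_0+\eps J_1)\le(C_\eta+\eps C')M\qquad(0\le\eps\le\eps_0).
\end{equation}
Put $M'=(C_\eta/\eps_0+C')M$. We claim that there is $F_j\in\mathcal A_j$ with
\begin{equation}\label{e:both}
J_0(F_j)\le C_\eta M+1/j,\qquad J_1(F_j)\le M'+1.
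\end{equation}
The pairs $(x_0,x_1)\in\mathbb R^2$ with $x_0\ge J_0(F)$ and $x_1\ge J_1(F)$ for some $F\in\mathcal A_j$ form a convex set. It suffices to show that $(C_\eta M,M')$ is in its closure. If it were not, separation would give $p_0,p_1\ge0$, not both zero, with
\[\inf_{\mathcal A_j}(p_0J_0+p_1J_1)>p_0C_\eta M+p_1M'.\]
If $p_1\le\eps_0p_0$, this contradicts \eqref{e:pert} with $\eps=p_1/p_0$. If $p_1>\eps_0p_0$, the infimum is at most $(p_1/\eps_0)\inf(J_0+\eps_0J_1)\le p_1M'$, again a contradiction. This proves \eqref{e:both}.

\subsection{The weak limit and the end of the proof}

On each compact set, $(1+\psi^2)^{-1}\le C(\eta''+\eta_1'')(\psi)$. So by \eqref{e:both}, the forms $F_j$ are locally bounded in $L^2$ for the density $(1+\psi^2)^{-1}e^{-\varphi}$. The form $F^0$ also lies locally in this space. This density locally dominates a positive multiple of $e^{-\phi}$. A subsequence of $F_j$ therefore converges weakly to a closed form $F\in L^2_\loc(\phi)$, and \eqref{e:both} gives \eqref{e:opt}.

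It remains to identify the class of $F$. Take a locally finite cover of $X$ by balls $B_i''$ as in Lemma \ref{l:refined}, with a subordinate partition of unity $\{\xi_i\}$. For large $j$, the form $F_j-F^0$ is closed and lies in $L^2(B_i,\varphi)$, and $\|F_j-F^0\|_*$ is bounded in $j$. Applying Lemma \ref{l:refined} and taking weak limits, we obtain
\[F-F^0=w_i+\db b_i\ \text{ on }B_i'',\qquad w_i,b_i\in L^2(B_i'',\varphi).\]
Put $b=\sum\xi_ib_i$. Then
\[F-F^0-\db b=\sum_i\big(\xi_iw_i-\db\xi_i\wedge b_i\big)\]
is closed and lies in $L^2_\loc(\varphi)$. In particular $b\in\Gamma(X,\mathcal L_\phi^{q-1})$. Hence $F$ has the same class as $F^0$, and so the same class as $v$.\qed

\end{document}
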